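\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\avg}[2]{\langle #1\rangle_{#2}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:} }
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Annihilation of Ginzburg-Landau point vortices]{A Universal Annihilation Rate for Ginzburg-Landau Point Vortices on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

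\begin{abstract}
We consider point vortices of degrees $\pm1$ on a closed Riemannian surface, driven by the Ginzburg-Landau renormalized energy and by thermal noise, with opposite vortices removed when they collide. At every positive temperature we prove that the expected number of vortices at time $t$ is at most $C/t$, where $C$ depends neither on the initial number of vortices nor on their positions. This is the rate predicted by the theory of phase ordering. It cannot be improved, and it holds per unit area uniformly under dilations of the surface. In particular, the expected time for all vortices to disappear is at most a multiple of the area. Finally, at zero temperature, we show that on a sphere of nonnegative curvature almost every configuration is annihilated in finite time.
\end{abstract}
\maketitle

\section{Introduction}

The motion of a fixed number of Ginzburg-Landau vortices is well understood. Far less is known about a large population of vortices of both signs, such as the one left in a superfluid film or a planar magnet after a sudden cooling. Such a system becomes ordered only as fast as its vortices annihilate, and this article is about how fast that is.

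Let $(\M,g)$ be a closed surface, and place on it vortices $\ba=(a_1,\dots,a_N)$ with degrees $d_i=\pm1$ and $\sum_i d_i=0$. Their energy is
\begin{equation}\label{W}
W(\ba)=\pi\sum_{i\ne j}d_id_j\,G(a_i,a_j)+\pi\sum_iG_*(a_i),
\end{equation}
where $G$ is the Green function and $G_*$ is its regular part on the diagonal. When $\M$ is simply connected, $W$ is the renormalized energy \cite{BBH,Ba} associated with
\[
\int_\M\frac{|\nabla u|^2}{2}+\frac{(1-|u|^2)^2}{4\e^2}\,dv_g .
\]
In that case Chen and Sternberg \cite{CS} proved that, as $\e\to0$ and up to the first collision, the vortices of the Ginzburg-Landau heat flow follow the gradient flow of $W$, and those of the Gross-Pitaevskii equation follow its Hamiltonian flow. The planar laws are due to \cite{Li,JS,CJ,LX}, and the planar heat flow was continued through collisions in \cite{BOS,S3}. In higher genus \eqref{W} is the energy of the Coulomb gas; the Ginzburg-Landau energy then carries a further term coming from harmonic forms \cite{IJ}, which we do not include.

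We study the combination of the two motion laws with noise,
\begin{equation}\label{SDE}
da_i=-\frac1\pi\big(\nabla_{a_i}W+\beta d_i\,\mathbb J\nabla_{a_i}W\big)\,dt+\sqrt{2T}\,dB_i ,
\end{equation}
and we remove two opposite vortices when they meet. Here $\mathbb J$ is rotation by $\pi/2$, $\beta\in\R$, the $B_i$ are independent Brownian motions on $\M$, and $T\ge0$ is the temperature. This is the usual Langevin model for vortices in a film \cite{AHNS}, without thermal creation of pairs. For $T=\beta=0$ it is the system studied in Section 5 of \cite{CS}. There annihilation is expected to be generic, and it is proved on the round sphere when all vortices start in a cap that shrinks as $N$ grows, under a hypothesis on the degrees that meet at collisions.

The physics literature makes a quantitative prediction. The distance between vortices should grow like $\sqrt t$, so that their density decays like $1/t$; see \cite{IK,GRC} for charged particles and \cite{YPKH,Br,JC} for the XY model, where a scale-dependent mobility adds a logarithm. The long-range force is essential to this prediction. Without it the two species segregate \cite{TW}, and Bramson and Lebowitz \cite{BL} proved that the density in the plane is then of order $t^{-1/2}$.

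To our knowledge, no decay rate that is uniform in the number of vortices has been proved in two dimensions. The method of Kohn and Otto \cite{KO} bounds coarsening rates from above, whereas here one must show that coarsening does take place. This is false for some deterministic data: $2n$ equally spaced vortices of alternating degree on the equator of the round sphere never move. The many-vortex limit of the heat flow in \cite{S2} requires vorticity of one sign, and the limit with annihilation in \cite{MPP} is one-dimensional. For the planar stochastic system with both signs, well-posedness is studied in \cite{MPS,MT}, and \cite{MPS} also derives a mean-field limit without annihilation.

The main result of this article, Theorem \ref{main}, is that any amount of noise forces the predicted rate. If $N(t)$ is the number of vortices at time $t$, then for every $T>0$, on every closed surface and \emph{for every initial configuration},
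\begin{equation}\label{law}
\E N(t)\le\frac Ct\,e^{-ct},\qquad \PP\big(N(t)\ge m\big)\le2e^{-cmt}\qquad(t>0,\ m\ge1),
\end{equation}
with constants independent of $N(0)$. By scaling, the expected density on a square torus of any size is at most $C/t$. The supremum of $\E N(t)$ over initial configurations is of exact order $1/t$ as $t\to0$, by Theorem \ref{sharp}.

In Section 3 we construct the flow as a limit of systems with finite cores. We claim no novelty for its well-posedness, but we need this particular approximation. The annihilation rate in the cores is matched to the inward flux of the Coulomb force, following an observation of Langevin \cite{La}.

In Section 4 we estimate the entropy of the law of the vortices. The point is that $\Delta W=O(N)$ away from collisions, so the drift almost preserves volume. The same property underlies the instability theorems of \cite{S1,C}. As a result, the noise dissipates entropy and the drift can do little to restore it. We also compare the entropy with its dissipation at a length scale $\ell$, by means of a tensorized logarithmic Sobolev inequality and a radial inequality on Voronoi cells in the manner of Dyson's lemma \cite{D,LY}. Entropy bounds for particles that react in pairs appear, for instance, in \cite{YRH}.

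Section 5 contains the key estimate, Proposition \ref{repulsion}. The repulsion between vortices of \emph{equal} degree keeps the law away from a Poisson law, and this forces a dissipation of order $N^2$. To prove it we must control the strain that all the other vortices exert on a pair of neighbors, with no bound on the energy or on the local density. We borrow two devices for this: smearing charges at the scale of their neighbors, as in \cite{LSZ}, and controlling singular forces by the Fisher information, as in \cite{FHM}.

In Section 6 we let $\ell$ grow like $\sqrt t$ and close the estimates, much as in Nash's bound for the heat kernel. In Section 7 we return to $T=0$. Theorem \ref{zero} shows that on a sphere of nonnegative curvature almost every configuration is annihilated, without the two hypotheses of \cite{CS}.

Our results concern the point-vortex system and not the Ginzburg-Landau equation at fixed $\e$. We obtain no rate of decay at $T=0$, and our lower bound uses initial data that depend on $t$. The notation is collected in the next section.

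\section{Notation}

The surface $\M$ is smooth, closed, connected and oriented, with area $|\M|$. We write $\rho(x,y)$ for the geodesic distance, $\rho_{ij}=\rho(a_i,a_j)$, $B(x,r)$ for an open ball, and $\avg{f}{D}$ for the average of $f$ over $D$. We fix $\ell_0\in(0,1)$ so small that each ball of radius $20\ell_0$ is convex and lies in one of finitely many isothermal charts, with a conformal factor that varies by at most one percent on the ball, and so that $\Delta_x\rho\ge1/(2\rho)$ there. We also fix a smooth $\zeta:[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$.

Constants $c,C>0$ depend only on $(\M,g)$, $T$ and $\beta$ unless more is indicated. In particular they do not depend on the number of vortices.

The symmetric Green function satisfies $-\Delta_xG=2\pi(\delta_y-|\M|^{-1})$. Since $\Delta_x\ln\rho$ extends smoothly across the diagonal, $G+\ln\rho$ is smooth near the diagonal, and $G_*$ is its restriction to the diagonal.

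Fix a smooth radial probability density $\chi$ on $\R^2$, supported in the unit disc and positive on $\{|x|\le1/2\}$. Let $\mu(r)$ be its mass in the disc of radius $r$. For $0<\alpha\le\ell_0$ set
\[
G_\alpha=G-\int_{\rho/\alpha}^\infty\frac{1-\mu(s)}{s}\,ds,\qquad \chi_\alpha=\alpha^{-2}\chi(\rho/\alpha).
\]
Then $G_\alpha$ is smooth on $\M\times\M$. Using $\Delta_x\rho=\rho^{-1}+O(\rho)$ we find
\begin{gather}
|\nabla_xG_\alpha|\le\frac{C}{\max(\alpha,\rho)},\qquad|\nabla_x(G-G_\alpha)|\le\frac{\one_{\rho<\alpha}}{\rho},\label{G1}\\
-\nabla_xG_\alpha=\frac{\mu(\rho/\alpha)}{\rho}\nabla_x\rho+O(1)\quad\mbox{for }\rho<\ell_0,\label{G2}\\
-\Delta_xG_\alpha=2\pi\chi_\alpha-2\pi|\M|^{-1}+O(\one_{\rho<\alpha}).\label{G3}
\end{gather}

The space of configurations is $\X=\bigsqcup_{n\ge0}\M^n\times\M^n$, where the two factors hold the positive and the negative vortices and $N=2n$. Configurations that differ by a relabeling of vortices of equal degree are identified, so functions on $\X$ are symmetric. We use the measure $d\ba=(n!)^{-2}\prod_idv_g(a_i)$, and $\Omega\subset\X$ is the set where all points are distinct.

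For a probability density $F=(F_n)$ on $\X$, with expectation $\E$, the entropy and Fisher information are
\[
H=\int F\ln F\,d\ba,\qquad I=\int\frac{|\nabla F|^2}{F}\,d\ba=\E\sum_i|\nabla_{a_i}\ln F|^2 .
\]
Jensen's inequality gives $\E\phi\le H+\ln\int e^\phi\,d\ba$ for any function $\phi$. Since $\int z^Nd\ba\le e^{2z|\M|}$, we have in particular
\begin{equation}\label{jensen}
\E N\,\ln z\le H+2z|\M|\qquad\mbox{for all }z>0.
\end{equation}

\section{Flow of Point Vortices Past Collisions}

In this section $T\ge0$. With $\mathbb A_i=1+\beta d_i\mathbb J$, the drift in \eqref{SDE} is
\begin{equation}\label{V}
V_i=-\mathbb A_i\Big(2\sum_{j\ne i}d_id_j\nabla_xG(a_i,a_j)+\nabla G_*(a_i)\Big).
\end{equation}
We realize each Brownian motion by a Stratonovich equation with smooth coefficients, so that different processes can be driven by the same noise. From any point of $\Omega$, equation \eqref{SDE} has a unique solution up to the time $\tau$ at which it leaves every compact subset of $\Omega$.

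\begin{defi}\label{flow}
Suppose that $\tau<\infty$ and that, as $t\uparrow\tau$, the solution converges to a configuration in which exactly two vortices coincide, and these have opposite degrees. Then we remove these two at time $\tau$ and restart \eqref{SDE} with the others. Repeating this gives a right-continuous process $\ba(t)$ with $N(t)$ vortices.
\end{defi}

We approximate $\ba$ by a process $\ba^\e$ with cores of size $\e$. Its drift $V^\e$ is \eqref{V} with $G_{2\e}$ in place of $G$, and each pair of opposite vortices is removed at the rate
\[
\kappa(a_i,a_j)=8\pi\chi_{2\e}(a_i,a_j).
\]
Note that $\iint\kappa\le C$, and that $\kappa\ge c\e^{-2}$ where $\rho\le\e$. Let $S_+$ and $S_-$ be the sums of $\kappa(a_i,a_j)$ over unordered pairs of equal and of opposite degree. The terms containing $\mathbb J$ are divergence free, and $\sum_{i\ne j}d_id_j=-N$. Hence \eqref{G3} gives
\begin{equation}\label{div}
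\dv V^\e\ge S_+-S_--CN-C\sum_{i\ne j}\one_{\rho_{ij}<2\e}.
\end{equation}

Call a probability density \emph{admissible} if, for some $n_0$, it is smooth and positive for $n\le n_0$ and zero for $n>n_0$. If $\ba^\e(0)$ has an admissible density, then so does $\ba^\e(t)$, and this density solves
\begin{equation}\label{FP}
\partial_tF_n=T\Delta F_n-\dv(V^\e F_n)-S_-F_n+\iint\kappa(x,y)F_{n+1}(\ba,x,y)\,dx\,dy .
\end{equation}

Let $Z_\delta$ be the set of configurations in which two different pairs, possibly with a vortex in common, are both at distance less than $\delta$.

\begin{lem}\label{bounded}
Let $F(0)$ be admissible and $t_0<\infty$. There is a constant $C_*$, depending on $F(0)$ and $t_0$ but not on $\e$, such that $F\le C_*$ on $[0,t_0]$ and, for small $\delta$,
\[
\PP\big(\ba^\e(t)\in Z_\delta\mbox{ for some }t\le t_0\big)\le C_*\delta^2 .
\]
\end{lem}

\begin{proof}
By \eqref{div} we have $\dv V^\e+S_-\ge-Cn_0^2$. Since $\iint\kappa\le C$, the maximum principle for \eqref{FP} gives the bound on $F$.

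Let $\phi=\sum\zeta(\rho_p/\delta)\zeta(\rho_{p'}/\delta)$, summed over distinct pairs $p,p'$. Then $\phi\ge1$ on $\overline{Z_\delta}$, and removing vortices does not increase $\phi$. Its support has measure $O(\delta^4)$. By \eqref{G1}, the integral of $|V^\e|$ over this support is $O(\delta^3)$. Therefore
\[
\E\phi(\ba^\e(0))+\int_0^{t_0}\E\big(|V^\e\cdot\nabla\phi|+T|\Delta\phi|\big)\,dt\le C_*\delta^2 ,
\]
and the claim follows from It\^o's formula, stopped on reaching $\overline{Z_\delta}$.
\end{proof}

From now on $o(1)$ denotes a quantity that tends to zero with $\e$, for a fixed admissible $F(0)$, locally uniformly in time. As $F$ is bounded, for each fixed $A$ we have
\begin{equation}\label{small}
\E\sum_{i\ne j}\one_{\rho_{ij}<A\e}+\E\sum_{i,j,k\ \rm distinct}\frac{\one_{\rho_{jk}<A\e}}{\rho_{ij}\,\rho_{jk}}=o(1).
\end{equation}

\begin{lem}\label{pair}
Fix $\delta$ and the number of vortices. Start $\ba$, or $\ba^\e$ with $\e\le\eta$, from a configuration outside $Z_\delta$ in which two opposite vortices are at distance at most $\eta$. As $\eta\to0$, the probability that this pair is the next to be removed tends to one. The time until its removal, and the displacement of every vortex during that time, tend to zero in probability. All of this is uniform in $\e$ and in the configuration.
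\end{lem}

\begin{proof}
We treat $\ba$ as the case $\e=0$, $\mu=1$. Consider any close pair $i,j$, and suppose that all other distances exceed $\delta/2$. By \eqref{G2}, the diffusion part of the generator acts on a function $\phi$ of $\rho=\rho_{ij}$ as
\begin{equation}\label{radial}
2T\Big(\phi''+\frac{\phi'}{\rho}\Big)+4d_id_j\frac{\mu(\rho/2\e)}{\rho}\,\phi'+O(|\phi'|).
\end{equation}
Here and below in this proof, constants may depend on $\delta$ and $N$.

For the given pair take $\phi=\rho^\theta$ when $\rho\ge\e$ and $\phi=\e^\theta(1-\frac\theta2+\frac\theta2\rho^2/\e^2)$ when $\rho\le\e$, and set $\phi=0$ after the removal. For $\rho\ge\e$, expression \eqref{radial} is at most $\theta\rho^{\theta-2}(2T\theta-4\mu(1/2)+O(\rho))$. For $\rho\le\e$ it is at most $\e^{\theta-2}(4T\theta+O(\e))$, while the removal contributes $-\kappa\phi\le-c\e^{\theta-2}$. Fix $\theta\in(0,1]$ small. Then the full generator is at most $-c/\max(\rho,\e)$ as long as $\rho\le\sqrt\eta$ and $\eta$ is small.

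Stop when the pair is removed, when $\rho=\sqrt\eta$, or when another distance falls to $\delta/2$. By optional stopping, the second event has probability at most $\eta^{\theta/2}$, and
\[
\E\int\frac{dt}{\max(\rho,\e)}\le C\eta^\theta ,
\]
the integral being taken up to the stopping time. The integrand bounds both $1$ and the drift, up to a constant. So the positions have limits at the stopping time, and the elapsed time and the displacements tend to zero in probability. In particular the probability of the third event tends to zero.
\end{proof}

\begin{prop}\label{conv}
The process of Definition \ref{flow} is almost surely defined for all time, for almost every starting point in $\Omega$, and for every starting point if $T>0$. If the initial law is admissible, then $\ba^\e(t)\to\ba(t)$ in probability for all but countably many $t$.
\end{prop}

\begin{proof}
Take an admissible initial law and fix $t_0$. We argue by induction on the collisions. Assume that $\ba$ is defined up to its $m$th collision, and that, if this occurs before $t_0$, the time of the $m$th removal for $\ba^\e$ and the configuration just after it converge in probability to those of $\ba$. This is trivial for $m=0$.

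On a compact subset of $\Omega$ the two processes have the same smooth coefficients when $\e$ is small, and no removal occurs. So for each $\eta>0$ they stay close, in probability, until the least distance in $\ba$ falls to $\eta$. By Lemma \ref{bounded}, outside an event of probability $O(\delta^2)$, the process $\ba$ avoids $Z_\delta$ up to the earlier of $t_0$ and its next exit time from $\Omega$.

Suppose that $d_i=d_j$. By \eqref{radial}, the generator of $\ba$ applied to $\zeta(2\rho_{ij}/\delta)\ln(1/\rho_{ij})$ is bounded above outside $Z_\delta$. Hence the probability that such a pair comes within distance $\eta$, before time $t_0$ and before $Z_\delta$ is reached, tends to zero with $\eta$. If instead an opposite pair comes within distance $\eta$, we apply Lemma \ref{pair} to both processes. Letting $\e\to0$, then $\eta\to0$, then $\delta\to0$ completes the induction. The convergence holds at each $t$ that is almost surely not a collision time.

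This proves that $\ba$ is defined from almost every starting point. If $T>0$ and the starting point is arbitrary, the law of $\ba(s)$ on the event $\{\tau>s\}$ is absolutely continuous, by ellipticity. Since $\PP(\tau>s)\to1$ as $s\to0$, the Markov property finishes the proof.
\end{proof}

\section{Entropy Estimates for Vortices on a 2-Manifold}

Throughout this section and the next, $F$ solves \eqref{FP} with admissible data and $\E$ refers to $\ba^\e(t)$. For a length $\ell>0$ we define
\[
H_\ell=H+\E N\,\ln\ell^2 .
\]
Up to a normalizing constant, this is the entropy relative to a gas of density $\ell^{-2}$. Taking $z=e\ell^{-2}$ in \eqref{jensen} gives
\begin{equation}\label{NH}
\E N\le H_\ell+C\ell^{-2}.
\end{equation}

\begin{prop}\label{entropy}
For any positive $C^1$ function $\ell(t)$,
\[
\frac{d}{dt}H_\ell\le-TI-\E S_++\Big(C+\frac{2\dot\ell}{\ell}\Big)\E N+C\ell^{-4}+o(1).
\]
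\end{prop}

\begin{proof}
For a function $\Phi$ of $(\ba,x,y)$, write $[\![\Phi]\!]=\sum_n\int\!\!\iint\kappa(x,y)\,\Phi\,dx\,dy\,d\ba$. By symmetry, $\E S_-=[\![F_{n+1}]\!]$. From \eqref{FP} we obtain $\frac{d}{dt}\E N=-2\E S_-$ and
\[
\frac{dH}{dt}=-TI-\E\dv V^\e+\Big[\!\!\Big[F_{n+1}\ln\frac{F_n}{F_{n+1}}\Big]\!\!\Big].
\]
Using \eqref{div} and \eqref{small}, we find
\begin{align*}
\frac{d}{dt}H_\ell\le{}&-TI-\E S_++\Big(C+\frac{2\dot\ell}{\ell}\Big)\E N+o(1)\\
&+\Big[\!\!\Big[F_{n+1}\Big(1+\ln\frac{\ell^{-4}F_n}{F_{n+1}}\Big)\Big]\!\!\Big].
\end{align*}
Since $p(1+\ln(q/p))\le q$ for $p,q>0$, the last term is at most $\ell^{-4}[\![F_n]\!]\le C\ell^{-4}$.
\end{proof}

Now let $2\e<\ell\le\ell_0$. For each vortex $a_i$, let $r_i\le s_i$ be the distances to the nearest and second nearest vortices \emph{of the same degree}, each replaced by $\ell$ if it is larger than $\ell$ or does not exist. If $r_i<\ell$, let $i'$ be the index of the nearest one, which is unique for almost every configuration. We set $w_i=1/\max(r_i,\e)$ and
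\[
Q=\sum_iw_i^2,\qquad R=\sum_is_i^{-2},\qquad U=\sum_i\ln(\ell w_i)\ge0 .
\]
We also put $\mathcal I=\{i:\e<r_i<\ell\}$ and $P=\sum_{i\in\mathcal I}r_i^{-2}$.

\begin{lem}\label{geom}
{\rm(a)} Each index equals $i'$ for at most $C$ values of $i$, and $w_i\le w_{i'}$.

{\rm(b)} Among vortices of one degree, the balls $B(a_i,r_i/2)$ are disjoint, and no point lies in three of the balls $B(a_i,s_i/2)$.

{\rm(c)} We have $N\le\ell^2R$, $\ N^2\le CR$, $\ U\le\ell^2Q$ and $Q\le P+CS_++\ell^{-2}N$.
\end{lem}

\begin{proof}
If $i'=k'=j$, then $\rho_{ik}\ge\max(\rho_{ij},\rho_{kj})$, so the angle between $a_i$ and $a_k$ seen from $a_j$ is bounded below. Also $r_{i'}\le r_i$. This proves (a).

The first claim of (b) is clear. If three balls $B(a_i,s_i/2)$ have a common point, take the one with the largest $s_i$. The other two centers are at distance less than $s_i$ from $a_i$, which is impossible.

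By (b), $\sum s_i^2\le C$, and so $N^2\le CR$ by the Cauchy-Schwarz inequality. If $r_i\le\e$, then $w_i^2\le C\kappa(a_i,a_{i'})$. The rest of (c) is immediate.
\end{proof}

\begin{lem}\label{lsi}
We have $H_\ell+\E U\le C\ell^2\,(I+\E Q+\E R)$.
\end{lem}

\begin{proof}
Subdividing a fixed triangulation, we partition $\M$ into cells $D$ of diameter at most $\ell$, each uniformly bi-Lipschitz to an equilateral triangle of side $\ell$. Normalized area on each cell satisfies a logarithmic Sobolev inequality with constant $C\ell^2$. By tensorization, so does every product of cells, with the same constant (see \cite[Chapter 5]{BGL}). Thus, if $\bar F$ is the average of $F$ on each product of cells,
\[
H\le C\ell^2I+\E\ln\bar F .
\]
Let $n_D^\pm$ count the vortices of degree $\pm1$ in $D$. By symmetry, the probability of given values of these numbers is $\bar F\prod_{D,\pm}|D|^{n_D^\pm}/n_D^\pm!$, and it is at most one. Hence
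\[
\ln\bar F\le\sum_{D,\pm}n_D^\pm\ln\frac{n_D^\pm}{|D|}\le\sum_{D,\pm}(n_D^\pm)^2+N\ln(C\ell^{-2}).
\]
By Lemma \ref{geom}(b), $\sum_{a_i\in D}s_i^2\le C\ell^2$. Therefore $(n_D^\pm)^2\le C\ell^2\sum_{a_i\in D}s_i^{-2}$, and we conclude with Lemma \ref{geom}(c).
\end{proof}

Next we show that $R$ is of lower order than $Q$. The reason is that $r^{-2}$ fails to be integrable in the plane: unless the Fisher information is large, the nearest neighbor is often much closer than the second.

\begin{lem}\label{hardy}
For each $\delta>0$ there is $C_\delta$ such that
\[
\E R\le\delta\,\E Q+C_\delta\big(I+\ell^{-2}\E N\big)+o(1).
\]
\end{lem}

\begin{proof}
Fix $A\ge2$ and $\eta\in(0,1/4)$. The terms of $R$ with $s_i=\ell$ add up to at most $\ell^{-2}N$. The other terms with $s_i\le A\e/\eta$ have expectation $o(1)$, by \eqref{small}.

Suppose then that $A\e/\eta<s_i<\ell$. Put $j=i'$, and let $\sigma_j$ be the distance from $a_j$ to the nearest vortex of its degree other than $a_i$. Then $\sigma_j\le r_i+s_i\le2s_i$. If $s_i\ge A\sigma_j$, then $s_i^{-2}\le A^{-2}w_j^2$, and by Lemma \ref{geom}(a) these terms add up to at most $CA^{-2}Q$. In the remaining case
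\begin{equation}\label{case}
\e/\eta<\sigma_j<2\ell,\qquad r_i<\min(A\sigma_j,\ell),\qquad s_i^{-2}\le4\sigma_j^{-2}.
\end{equation}

Freeze all vortices except $a_i$, and regard $f=\sqrt F$ as a function of $a_i$. The numbers $\sigma_j$ depend only on the frozen vortices of degree $d_i$. Consider their Voronoi cells. For each $j$ with $\e/\eta<\sigma_j<2\ell$, let $D_j$ be the part of the cell of $a_j$ that lies in $B(a_j,\min(A\sigma_j,\ell))$. These sets are essentially disjoint, and $D_j$ is star-shaped about $a_j$ and contains $B(a_j,\sigma_j/2)$. In case \eqref{case} we have $a_i\in D_j$.

Write $\sigma=\sigma_j$. A geodesic ray from $a_j$ stays in $D_j$ for a length $L\in[\sigma/2,A\sigma]$. Along it, for $0<r,\tilde r<L$,
\[
f(r)^2\le2f(\tilde r)^2+2\,|\ln(r/\tilde r)|\int_0^Lf'(s)^2\,s\,ds .
\]
Integrate against $\sigma^{-2}r\,dr$ on $(0,L)$, and average against $d\tilde r/\tilde r$ on $(\eta\sigma,\sigma/2)$. When $a_i$ is at such a distance $\tilde r$ from $a_j$, we have $w_i=1/\tilde r$. Integrating over the rays gives
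\[
\sigma_j^{-2}\int_{D_j}f^2\le\frac{CA^2}{\ln(1/2\eta)}\int_{D_j}w_i^2f^2+C_{A,\eta}\int_{D_j}|\nabla f|^2 .
\]
Sum over $j$, integrate over the frozen vortices and sum over $i$. The terms \eqref{case} then contribute at most $CA^2(\ln(1/2\eta))^{-1}\E Q+C_{A,\eta}I$. It remains to choose $A$ large and then $\eta$ small.
\end{proof}

\section{Repulsion of Vortices of Equal Degree}

We now compute how $U$ evolves. Two neighbors of equal degree separate under their mutual force, and we must show that the other vortices cannot cancel this effect on average. For $i\in\mathcal I$ and a function $\phi$ on $\M$, write
\[
[\phi]_i=\nabla_x\rho(a_i,a_{i'})\cdot\mathbb A_i\nabla\phi(a_i)+\nabla_y\rho(a_i,a_{i'})\cdot\mathbb A_i\nabla\phi(a_{i'}).
\]
This is the rate at which the field $\mathbb A_i\nabla\phi$ stretches the pair. Note that $\mathbb A_i=\mathbb A_{i'}$. We smear each vortex at the scale of its second neighbor, by setting
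\[
\alpha_k=s_k/4,\qquad B_k=B(a_k,\alpha_k),\qquad h=\sum_kd_k\,G_{\alpha_k}(\cdot,a_k).
\]
The following estimate involves no probability.

\begin{lem}\label{strain}
For each $\delta>0$ and almost every configuration,
\[
\sum_{i\in\mathcal I}\frac{|[h]_i|}{r_i}\le\delta Q+C_\delta R .
\]
\end{lem}

\begin{proof}
Let $\nu=\sum_k\alpha_k^{-2}\one_{B_k}$. Since $\sum d_k=0$, \eqref{G3} gives $|\Delta h|\le C\nu$. By Lemma \ref{geom}(b), $\int\nu^2\le CR$. The $L^2$ estimate for the Laplacian then yields
\begin{equation}\label{L2}
\int_\M q^2\le CR,\qquad\mbox{where }q=|\mbox{Hess }h|+|\nabla h|+\nu .
\end{equation}

Fix $i\in\mathcal I$, and let $r=r_i$ and $B^*=B(a_i,5r)$. We work in an isothermal chart, with Euclidean derivatives. Let $D$ be a Euclidean disc centered at $a_i$ with $B(a_i,2r)\subset D\subset B(a_i,3r)$. Write $h=h_1+h_2$, where $h_1$ is the Newtonian potential of $\one_D\Delta h$ and $h_2$ is harmonic in $D$. Then
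\[
\sup_D|\nabla h_1|\le C\Gamma,\qquad\Gamma:=\sum_{B_k\cap D\ne\emptyset}\min\big(\alpha_k^{-1},\,r\alpha_k^{-2}\big).
\]
Consider a ball $B_k$ that meets $D$. If $\alpha_k\le r$, then $B_k\subset B^*$ and $\alpha_k^{-1}\le C\int_{B_k}\alpha_k^{-3}$. If $\alpha_k>r$, then $B_k\cap B^*$ contains a ball of radius $r$. Since $\sum\alpha_k^{-3}\one_{B_k}\le\nu^{3/2}$, it follows that
\[
\Gamma\le Cr^2\avg{\nu^{3/2}}{B^*}+Cr\avg{\nu}{B^*}.
\]

Let $p=\avg{\nabla h}{D}$. The interior estimate for the harmonic field $\nabla h_2-p$ and Poincar\'e's inequality give
\[
\sup_{B(a_i,r)}|\nabla h-p|\le C\avg{|\nabla h-p|}{D}+C\Gamma\le Cr\avg{q}{B^*}+C\Gamma .
\]
In the chart, $\mathbb A_i$ is a constant matrix and the vectors $\nabla_x\rho$ and $\nabla_y\rho$ add up to $O(r)$. So the constant part $p$ contributes only $O(r|p|)$ to $[h]_i$, and $|p|\le C\avg{q}{B^*}$. By the inequalities of Young and H\"older,
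\[
\frac{|[h]_i|}{r}\le C\avg{q}{B^*}+Cr\avg{q^{3/2}}{B^*}\le\frac{\delta}{r^2}+C_\delta\,r^2\avg{q^{3/2}}{B^*}^{4/3}.
\]
Let $\mathsf M$ be the Hardy-Littlewood maximal operator. On $B(a_i,r/2)$ we have $\avg{q^{3/2}}{B^*}\le C\,\mathsf M(q^{3/2})$, and no point lies in more than two of these balls. Therefore
\[
\sum_{i\in\mathcal I}\frac{|[h]_i|}{r_i}\le\delta Q+C_\delta\int_\M\big(\mathsf M(q^{3/2})\big)^{4/3}.
\]
The maximal theorem in $L^{4/3}$ and \eqref{L2} complete the proof.
\end{proof}

\begin{prop}\label{repulsion}
Let $\ell^2=\lambda t$ with $0<\lambda\le\ell_0^2$. For almost every $t\in(0,1]$,
\[
\frac{d}{dt}\E U\le-c\,\E Q+C\big(I+\E S_++\ell^{-2}\E N\big)+o(1).
\]
The constants do not depend on $\lambda$, and the error is uniform on compact subsets of $(0,1]$.
\end{prop}

\begin{proof}
We call a function of the configuration \emph{controlled} if, for every $\delta>0$, its expectation is at most
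\[
\delta\,\E Q+C_\delta(I+\E R)+o(1).
\]

\step{1} The function $U$ is Lipschitz, and $\partial_tU\le N/2t\le\ell^{-2}N$. Removing vortices deletes nonnegative terms from $U$ and does not decrease any remaining $r_i$, so it does not increase $U$. Thus \eqref{FP} gives
\begin{equation}\label{dU}
\frac{d}{dt}\E U\le\ell^{-2}\E N+\E\,V^\e\cdot\nabla U-T\,\E\,\nabla U\cdot\nabla\ln F .
\end{equation}
By Lemma \ref{geom}(a), $|\nabla U|^2\le CQ$, so $T|\nabla U\cdot\nabla\ln F|$ is controlled. Moreover
\[
V^\e\cdot\nabla U=-\sum_{i\in\mathcal I}\frac{v_i}{r_i},\qquad v_i:=\nabla_x\rho(a_i,a_{i'})\cdot V_i^\e+\nabla_y\rho(a_i,a_{i'})\cdot V^\e_{i'} .
\]
In the mutual force of the pair, the part containing $\mathbb J$ is orthogonal to $\nabla\rho$, up to a bounded term. So by \eqref{G2},
\[
v_i=\frac{4\mu(r_i/2\e)}{r_i}+O(1)-2d_i\sum_{k\ne i,i'}d_k\,[G_{2\e}(\cdot,a_k)]_i ,
\]
and $\mu(r_i/2\e)\ge\mu(1/2)>0$ for $i\in\mathcal I$. In the last sum we replace $G_{2\e}$ by $G_{\alpha_k}$ and restore the terms $k=i,i'$. By \eqref{G1} we obtain
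\begin{equation}\label{split}
V^\e\cdot\nabla U\le-cP+C\sum_{i\in\mathcal I}\frac{|[h]_i|+s_i^{-1}+s_{i'}^{-1}}{r_i}+C(Y_0+Y_++Y_-),
\end{equation}
where
\[
Y_0=\sum\frac{\one_{\rho_{jk}<2\e}}{r_i\,\rho_{jk}},\qquad Y_\pm=\sum_{d_k=\pm d_i}\frac{\one_{\rho_{jk}<\alpha_k}}{r_i\,\rho_{jk}} .
\]
These sums run over $i\in\mathcal I$, $j\in\{i,i'\}$ and $k\notin\{i,i'\}$. The middle term of \eqref{split} is controlled, by Lemmas \ref{strain} and \ref{geom}(a). Also $\E Y_0=o(1)$, by \eqref{small}.

\step{2} We show that $Y_+$ is controlled. Suppose that $d_k=d_i$ and $\rho_{jk}<s_k/4$. At most one vortex of this degree is at distance less than $s_k$ from $a_k$. Hence $j=k'$ and $\rho_{jk}=r_k$, and the other member of the pair $\{i,i'\}$ is at distance at least $s_k$ from $a_k$. This gives $r_i\ge3s_k/4$.

The terms with $\rho_{jk}\le\e$ are already part of $Y_0$. Each other term is at most $2w_k/s_k$. Since $j=k'$, Lemma \ref{geom}(a) shows that each $k$ occurs in at most $C$ terms. So $Y_+\le Y_0+C\sum_kw_k/s_k$, which is controlled.

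\step{3} We show that $Y_-$ is controlled. By Lemma \ref{geom}(a),
\[
Y_-\le C\sum_{d_j=-d_k}w_j\frac{\one_{\rho_{jk}<\alpha_k}}{\rho_{jk}} .
\]
By Lemma \ref{geom}(b), for each $j$ at most two indices $k$ contribute. So the terms with $\rho_{jk}\ge\alpha_j$ add up to at most $C\sum_jw_j/s_j$, which is controlled.

For the remaining terms fix $j$ and $k$, and put $\alpha=\min(\alpha_j,\alpha_k)$. We freeze all vortices except $a_k$, at distinct positions. Then $\alpha$ is a positive Lipschitz function of $a_k$, with Lipschitz constant at most $1/4$. The weight $w_j$ does not depend on $a_k$, because the two degrees differ. The field $\xi=\zeta(\rho_{jk}/\alpha)\nabla_{a_k}\rho_{jk}$ satisfies
\[
|\xi|\le\one_{\rho_{jk}<2\alpha},\qquad\dv_{a_k}\xi\ge\frac{\one_{\rho_{jk}<\alpha}}{2\rho_{jk}}-\frac C\alpha\one_{\rho_{jk}<2\alpha}.
\]
Multiplying by $w_jF$ and integrating by parts in $a_k$, we obtain
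\[
\E\,w_j\frac{\one_{\rho_{jk}<\alpha}}{\rho_{jk}}\le C\,\E\,\one_{\rho_{jk}<2\alpha}\,w_j\big(|\nabla_{a_k}\ln F|+s_j^{-1}+s_k^{-1}\big).
\]
By Lemma \ref{geom}(b), each index belongs to at most two opposite pairs with $\rho_{jk}<2\alpha$. Summing over $j,k$ and using Young's inequality, we conclude that $Y_-$ is controlled.

\step{4} By Lemma \ref{geom}(c), $P\ge Q-CS_+-\ell^{-2}N$. Combining this with \eqref{dU} and \eqref{split}, and fixing $\delta$ small, we arrive at
\[
\frac{d}{dt}\E U\le-c\,\E Q+C\big(I+\E R+\E S_++\ell^{-2}\E N\big)+o(1).
\]
Finally we absorb $\E R$ by applying Lemma \ref{hardy} with a sufficiently small $\delta$.
\end{proof}

\section{Annihilation Law at Positive Temperature}

We are ready to prove \eqref{law}.

\begin{thm}\label{main}
Let $\M$ be a closed connected oriented surface, $T>0$ and $\beta\in\R$. There are constants $c,C>0$, depending only on $(\M,g)$, $T$ and $\beta$, with the following property. For every $n$ and every initial configuration of $n$ positive and $n$ negative vortices at distinct points, the flow of Definition \ref{flow} satisfies
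\[
\E N(t)\le\frac Ct\,e^{-ct},\qquad\PP\big(N(t)\ge m\big)\le2e^{-cmt}
\]
for all $t>0$ and $m\ge1$.
\end{thm}

\begin{proof}
\step{1} We first consider $\ba^\e$ with an admissible initial law, for $0<t\le1$. Let $\ell^2=\lambda t$, where $\lambda\le\ell_0^2$ will be chosen below, and define
\[
\Lambda=H_\ell+\omega\,\E U,\qquad\mathcal D=I+\E Q+\E R .
\]
We fix $\omega\in(0,1)$ so small that the terms $I$ and $\E S_+$ in $\omega$ times Proposition \ref{repulsion} use at most half of the dissipation in Proposition \ref{entropy}. As $2\dot\ell/\ell=1/t\le\ell^{-2}$, the two propositions give
\[
\Lambda'\le-c(I+\E Q)+C\ell^{-2}\E N+C\ell^{-4}+o(1).
\]
By Lemma \ref{hardy} we may replace $I+\E Q$ by $\mathcal D$, after changing the constants. Since $N^2\le CR$, we have $\ell^{-2}N\le\delta R+C_\delta\ell^{-4}$ for any $\delta>0$. Therefore
\[
\Lambda'\le-c\,\mathcal D+C\ell^{-4}+o(1).
\]
Lemma \ref{lsi} gives $\max(\Lambda,0)\le C\ell^2\mathcal D$, and so
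\[
\Lambda'\le-\frac{c_1}{\lambda t}\max(\Lambda,0)+\frac{C}{\lambda^2t^2}+o(1),
\]
with $c_1$ independent of $\lambda$. We now take $\lambda=\min(c_1/2,\ell_0^2)$. Then
\begin{equation}\label{nash}
(t^2\Lambda)'\le C+o(1).
\end{equation}

By Lemma \ref{bounded}, $H$ and $\E U$ are bounded above on $(0,1]$ uniformly in $\e$, with a bound depending on $F(0)$. Since $\ell\le1$, the same is true of $\Lambda$. Integrate \eqref{nash} from $t_*$ to $t$, let $\e\to0$ and then let $t_*\to0$. All dependence on $F(0)$ disappears, and we obtain $\limsup_{\e\to0}\Lambda(t)\le C/t$. Since $U\ge0$, \eqref{NH} gives
\begin{equation}\label{epsbound}
\limsup_{\e\to0}H_\ell(t)\le\frac Ct,\qquad\limsup_{\e\to0}\E N(t)\le\frac Ct .
\end{equation}

\step{2} From now on $N(t)$ refers to the point process. By Proposition \ref{conv} and right-continuity, $\E N(t)\le C/t$ for all $t<1$ and every admissible initial law. For fixed $t$, the bound therefore holds for almost every starting point. For an arbitrary starting point, the law of $\ba(s)$ on $\{\tau>s\}$ is absolutely continuous, so
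\[
\E N(t+s)\le\frac Ct+N(0)\,\PP(\tau\le s).
\]
Letting $s\to0$ we obtain, for every starting point,
\begin{equation}\label{short}
\E N(t)\le C/t\qquad\mbox{for }0<t\le1 ,
\end{equation}
the endpoint being covered because $N$ is nonincreasing.

\step{3} We claim that $\PP(N(3)=0)\ge c$ for every starting point. Let $p(\ba)$ be the probability that $N(1)=0$ when the flow starts at $\ba\in\Omega$. In any given time, the nondegenerate diffusion \eqref{SDE} has a positive probability of bringing two opposite vortices as close as we wish, while the other distances stay bounded below. By Lemma \ref{pair} and induction on the number of vortices, $p>0$ on $\Omega$.

Take an admissible initial law and a time $t_1\in[1/2,1]$ at which $\ba^\e(t_1)\to\ba(t_1)$. By \eqref{epsbound} and the lower semicontinuity of entropy, the law of $\ba(t_1)$ has entropy at most $C$. Applying Jensen's inequality of Section 2 with $\phi=A\one_E$, we see that
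\[
\PP(\ba(t_1)\in E)\le C/A\qquad\mbox{whenever }\int_Ed\ba\le e^{-A}.
\]
The measure $d\ba$ is finite on $\X$. So there is a $p_0>0$, independent of the initial law, such that $p(\ba(t_1))\ge p_0$ with probability at least $1/2$. Hence $\PP(N(2)=0)\ge p_0/2$. The claim follows for every starting point as in Step 2.

\step{4} By Step 3 and the Markov property, $\PP(N(t)>0)\le Ce^{-ct}$. For $t\ge1$ we apply \eqref{short} on the interval $[t-1,t]$ to get
\[
\E N(t)\le C\,\PP(N(t-1)>0)\le Ce^{-ct}.
\]
Together with \eqref{short}, this proves the first inequality of the theorem, after decreasing $c$.

In particular $\E N(s)\le C/s$ for all $s>0$. For $s=2C/m$ this gives $\PP(N(s)\ge m)\le1/2$ from every starting point. Since $N$ is nonincreasing, the Markov property yields $\PP(N(t)\ge m)\le2^{-\lfloor t/s\rfloor}$, which is the second inequality.
\end{proof}

\begin{cor}\label{density}
Let $T>0$. On the dilated surface $(\M,L^2g)$, for every initial configuration, the expected number of vortices per unit area at time $t$ is at most $C/t$. The expected time at which the last pair disappears is at most $CL^2$. The constant does not depend on $L>0$.
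\end{cor}

\begin{proof}
The dilation changes $W$ by a constant. So the flow for $L^2g$ at time $t$ has the law of the flow for $g$ at time $t/L^2$. Now apply Theorem \ref{main}, with $m=1$ for the second claim.
\end{proof}

The exponent in Theorem \ref{main} is optimal.

\begin{thm}\label{sharp}
Let $T\ge0$, and let $n$ positive and $n$ negative vortices be placed independently and uniformly on $\M$. Then $\E N(t)\ge n$ for $t\le c/n$. Consequently, for $T>0$ and all small $t$,
\[
\frac ct\le\sup_{\ba(0)\in\Omega}\E N(t)\le\frac Ct .
\]
\end{thm}

\begin{proof}
The initial density is $(n!)^2|\M|^{-2n}$ on $\M^n\times\M^n$. It is a limit, in total variation and in entropy, of admissible densities with $n_0=n$, so we may argue as if it were admissible. Take the constant length given by $\ell^{-2}=e^3n/|\M|$. Then $H_\ell(0)\le-6n$, and for $\ba^\e$ Proposition \ref{entropy} gives
\[
H_\ell(t)\le-6n+Cn^2t+o(1).
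\]
On the other hand, \eqref{jensen} with $z=n/|\M|$ gives $H_\ell(t)\ge-3\E N(t)-2n$. Thus $3\E N(t)\ge4n-Cn^2t-o(1)$. Proposition \ref{conv} and the monotonicity of $N$ give the first claim. For the second, take $n=\lfloor c/t\rfloor$.
\end{proof}

\begin{rk}
For $T\le1$ the constants in Sections 4 and 5 do not depend on $T$, and one can take $\omega$ and $\lambda$ proportional to $T$ in the proof of Theorem \ref{main}. This gives $\E N(t)\le CT^{-2}t^{-1}$ for $t\le1$, with $C$ independent of $T$. We do not claim that this dependence on $T$ is optimal.
\end{rk}

\section{Generic Annihilation at Zero Temperature}

Finally we take $T=0$ and let $\M$ be simply connected, as in \cite{CS}. In a conformal coordinate $b\in\mathbb C$ that omits one point of $\M$, write $g=e^{2f}|db|^2$. Then $G=-\ln|b-b'|+\phi(b)+\phi(b')$ for some function $\phi$, and $G_*=f+2\phi$. Since the degrees add up to zero, $\phi$ cancels in \eqref{W}, leaving
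\begin{equation}\label{Wconf}
W=\pi\sum_if(b_i)-\pi\sum_{i\ne j}d_id_j\ln|b_i-b_j| .
\end{equation}
The equilibria mentioned in the introduction show that some initial data must be excluded. Under a curvature condition it is enough to exclude a null set.

\begin{thm}\label{zero}
Let $\M$ be simply connected with Gaussian curvature $K_\M\ge0$, let $T=0$ and $\beta\in\R$, and let $n\ge1$. For almost every initial configuration of $n$ positive and $n$ negative vortices, every collision involves exactly two vortices, of opposite degrees, and no vortices remain after a finite time.
\end{thm}

\begin{proof}
The statement about collisions is contained in Proposition \ref{conv}. Since $-\Delta f=K_\M$, \eqref{Wconf} shows that on $\Omega$
\[
\dv V=-\frac1\pi\Delta W=\sum_iK_\M(a_i)\ge0,\qquad V\cdot\nabla W=-\frac1\pi|\nabla W|^2 .
\]
Let $E\subset\Omega$ be the set of nonempty configurations whose orbit never has a collision. The time-one map $\Phi$ sends $E$ injectively into itself and does not decrease measure. For $\gamma\in\R$ put
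\[
E_\gamma=E\cap\{W\le\gamma\},\qquad E'_\gamma=E\cap\{W\circ\Phi\le\gamma\}.
\]
Then $E_\gamma\subset E'_\gamma$ and $\Phi(E'_\gamma)\subset E_\gamma$. As the total measure is finite, $E'_\gamma\setminus E_\gamma$ is a null set. Letting $\gamma$ run over the rationals, we find that $W\circ\Phi=W$, and hence $\nabla W=0$, almost everywhere on $E$.

The Hessian of $W$ vanishes almost everywhere on $\{\nabla W=0\}$. But by \eqref{Wconf} the complex derivative $\partial_{b_1}\partial_{b_2}W=-\pi d_1d_2(b_1-b_2)^{-2}$ is never zero. Hence $E$ is a null set.

Now start the flow from an admissible law. By Lemma \ref{bounded} and Proposition \ref{conv}, the law of $\ba(t)$ has a bounded density for all but countably many $t$. So there is a sequence $t_k\to\infty$ such that, almost surely, $\ba(t_k)\notin E$ for every $k$. If some vortices survived forever, then $\ba(t)$ would lie in $E$ at all times after the last collision. This has probability zero.
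\end{proof}

It remains open whether randomness in the initial data alone produces the rate $1/t$ at $T=0$. The argument of Section 6 does not apply there, because it uses the noise to dissipate entropy.

\end{document}
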